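\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\O{{\mathcal O}}
\def\FT{{\mathcal F}}
\def\H{{\mathcal H}}
\def\SS{\operatorname{SS}}
\def\Hess{\operatorname{Hess}}

\begin{document}

\title{Restriction for algebraic varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Stein--Tomas restriction theorem over finite fields, in every dimension, for an arbitrary algebraic hypersurface on the set where its curvature is non-zero, and for smooth complete intersections. No Fourier decay is assumed. We deduce the affine restriction inequality for all polynomial graphs over $\F_q((t))$, on balls of radius $q^k$, with a constant independent of $q$.
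\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\F$ be a field with $q$ elements and let $\psi$ be a non-trivial additive character of $\F$. For functions on $\F^n$, $n\geq 2$, we write
$$\hat f(\xi)=\sum_x f(x)\psi(-x\cdot\xi),\qquad \check g(x)=q^{-n}\sum_\xi g(\xi)\psi(x\cdot\xi),$$
and we take norms with respect to counting measure. Given a variety $V\subset\A^n$ of dimension $m$, the $L^2$ restriction problem of Mockenhaupt and Tao \cite{MT} asks for which $p$ the inequality
\begin{equation}\label{restr}
\Big(q^{-m}\sum_{\xi\in V(\F)}|\hat f(\xi)|^2\Big)^{\frac12}\leq C\|f\|_p
\end{equation}
holds with $C$ independent of $q$. If $\sigma=q^{n-m}\chi_V$ satisfies $|\check\sigma(x)|\leq Cq^{-m/2}$ for $x\neq0$, then the argument of Tomas \cite{T} gives \eqref{restr} for $p'=2+\frac{4(n-m)}{m}$. For a hypersurface this is the Stein--Tomas exponent $p=\frac{2n+2}{n+3}$.

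This decay can fail badly even when the curvature is nowhere zero. For $V=SL_N\subset\A^{N^2}$, $|\check\sigma|$ has size $q^{-N}$ at matrices of rank one. For the part of the graph of $(\xi\cdot\xi)^2$ where $\xi\cdot\xi\neq0$, with $q$ odd, it has size $q^{-1/2}$ on the vertical axis, for every $n\geq4$. The Stein--Tomas range has been reached for particular families, among them quadrics (\cite{MT}, \cite{IK}), plane curves \cite{KS1}, homogeneous surfaces in $\A^3$ \cite{KS2} and the hypersurface $\xi_1\cdots\xi_n=1$ \cite{CKPS}. In \cite{FR} pointwise decay is replaced by a hypothesis on averages of $\check\sigma$. We know of no result that covers general hypersurfaces when $n\geq4$.

The same obstacle is met in $\R^n$. There the $L^2$ affine restriction problem asks for the Stein--Tomas inequality on the graph of $\phi$ with the weight $|K_\phi|^{1/(n+1)}$, where $K_\phi=\det\Hess\phi$. The damped decay estimates used for this purpose in \cite{KPV} are false in general \cite{CDMM}. Carbery, Kenig and Ziesler \cite{CKZ} managed without them for homogeneous polynomials in $\R^3$. Further results are a weak type estimate at $p=\frac43$ \cite{O}, an estimate for smooth surfaces in $\R^3$ with a slightly larger power of $|K_\phi|$ \cite{Li}, and the convex analytic case of finite type for $n\leq4$ \cite{LO}. For general polynomials with $n\geq4$ the problem is, as far as we know, open. We settle its finite field form.

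A \emph{variety} will be a locally closed subvariety of $\A^n$ defined over $\F$. Points, dimension and smoothness refer to the algebraic closure $\overline\F$.

\begin{theorem}\label{thm1}
a) Let $P$ be a polynomial over $\F$ of degree at most $d$, and let $1\leq r\leq n-1$. Let $V$ be the set of points where $P=0$, $\nabla P\neq0$ and
$$\operatorname{rank}\begin{pmatrix}\Hess P&\nabla P\\ (\nabla P)^t&0\end{pmatrix}\geq r+2.$$
Then \eqref{restr} holds with $m=n-1$, $p'=2+\frac4r$ and $C=C(n,d)$. In particular the Stein--Tomas inequality holds where this matrix is non-singular.

b) Let $V$ be the affine part of a smooth complete intersection of dimension $m\geq1$ in $\P^n$, defined by $n-m$ forms with degrees between $2$ and $d$. If the characteristic of $\F$ exceeds a constant depending on $n$ and $d$, then \eqref{restr} holds with $p'=2+\frac{4(n-m)}{m}$ and $C=C(n,d)$.
\end{theorem}

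The affine weight appears when there is more than one scale. Let $\O=\F[[t]]$. We give $\F((t))$ the absolute value with $|t|=q^{-1}$ and the Haar measure for which $\O$ has mass one, and we define Fourier transforms by the character $\sum a_jt^j\mapsto\psi(a_{-1})$.

\begin{theorem}\label{thm2}
Let $\phi\in\O[\xi_1,\dots,\xi_{n-1}]$ have degree at most $d$, and let $k\geq1$. There is a constant $C=C(n,d,k)$, independent of $q$ and $\phi$, such that
$$\Big(\int_{\O^{n-1}}|\hat f(\xi,\phi(\xi))|^2|K_\phi(\xi)|^{\frac1{n+1}}d\xi\Big)^{\frac12}\leq C\|f\|_{L^{\frac{2n+2}{n+3}}}$$
for all $f$ on $\F((t))^n$ supported in $\{|x|\leq q^k\}$.
\end{theorem}

Both theorems follow from one in which curvature is measured by the critical sets of linear functions. Let $S$ be a smooth variety of pure dimension $m$ and codimension $c=n-m\geq1$, with conormal spaces $N_\xi$, and let $V$ be a subvariety of $S$. We assume that $V=Z_1\setminus Z_2$, where each $Z_i$ is the zero set of at most $D$ polynomials of degree at most $D$. For $\nu\neq0$, $\xi\in V$ and integers $e\geq0$ we define
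$$C_\nu=\{\xi\in V\mid\nu\in N_\xi\},\qquad N_\xi(e)=\{\nu\in N_\xi\setminus\{0\}\mid\dim_\xi C_\nu\geq e\},$$
where $\dim_\xi$ is the local dimension at $\xi$. Our hypothesis is that, for some $\beta>0$ and $\kappa\geq0$,
\begin{equation}\label{hyp}
\dim N_\xi(e)\leq\beta(m-e+\kappa)\quad\text{whenever }N_\xi(e)\neq\emptyset.
\end{equation}

\begin{theorem}\label{thm3}
Suppose that \eqref{hyp} holds and let $p'=2+4\beta$. Then
$$q^{-m}\sum_{\xi\in V(\F)}|\hat f(\xi)|^2\leq C(n,D)\,q^{\kappa(\frac1p-\frac12)}\|f\|_p^2.$$
\end{theorem}

\noindent
{\bf Remarks:} 1. In large characteristic Theorem \ref{thm1} gives the Stein--Tomas exponent in the two examples above, where the decay argument gives at best $p'=2+\frac2N$ and $p'=6$. Part a) is the analogue of Greenleaf's theorem \cite{G}. Condition \eqref{hyp} is akin to Mockenhaupt's condition for quadratic manifolds in $\R^n$ \cite{M}.

2. If $V$ contains an affine subspace of dimension $a$ defined over $\F$, then taking $\hat f$ to be its characteristic function shows that \eqref{restr} requires $p'\geq\frac{2(n-a)}{m-a}$. The graph of $\xi_1\xi_2+\dots+\xi_{r-1}\xi_r$ thus shows that a) is sharp for even $r$. The graph of $\xi_1\cdots\xi_{n-1}$, $n\geq4$, shows that degenerate points cannot in general be included. In Theorem \ref{thm2}, Knapp's example for $\phi=\xi\cdot\xi$ and $\phi=t\,\xi\cdot\xi$ shows that the exponent and the power of $|K_\phi|$ are optimal.

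3. We have no useful control of the dependence on $k$ in Theorem \ref{thm2}. The problem for a fixed local field, and in particular for $\R$, is not solved here.\medskip

From now on $\sigma=q^c\chi_V$, and $C$ stands for constants that are independent of $q$ and need not be the same at each occurrence. The three theorems rest on the following decomposition, which is proved in Section \ref{sec3}.

\begin{proposition}\label{prop}
Suppose that \eqref{hyp} holds. For each integer $0\leq i<c$ we can write $\sigma=u_i+v_i$ with
$$\|u_i\|_\infty\leq Cq^i,\qquad\|\check v_i\|_\infty\leq Cq^{\frac\kappa2-\frac{i+1}{2\beta}},$$
where $C$ depends only on $n$ and $D$.
\end{proposition}

\noindent
{\bf Remark:} In the setting of Theorem \ref{thm1} a) this says that $\sigma$ acquires the decay $q^{-r/2}$ once a bounded function is subtracted from it. By Plancherel's theorem it follows that, for all $A,B\subset\F^n$,
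$$\#\{(a,b)\in A\times B\mid a-b\in V\}\leq C\big(q^{-1}|A||B|+q^{n-1-\frac r2}|A|^{\frac12}|B|^{\frac12}\big).$$

Our strategy has some resemblance to that of \cite{CKZ}. There the surface is cut into algebraically defined pieces on which the relevant quantities have essentially constant size, and Milnor's bound for Betti numbers keeps the number of pieces under control. Plancherel's theorem and a change of variables of bounded multiplicity then take the place of decay. That last step requires $p'=4$. Here we make algebraic cuts in $\xi$ and in $x$, repeatedly, using the Betti number bounds of \cite{SFFK}. Each round moves part of $\sigma$ into $u_i$ or $v_i$ and reduces the bound for what remains by a factor $q^{-1/2}$. It is this gain, at bounded cost, that we cannot reproduce over $\R$.

Plancherel's theorem shows that the process can continue as long as $\sigma$ satisfies a dual inequality when tested against trace functions. This is in the spirit of the Hahn--Banach arguments in \cite{Go}, while the stratification of exponential sums by size goes back to \cite{KL} and \cite{FK}. The dual inequality comes from an uncertainty principle, Lemma \ref{uncert}, modelled on the relation between Fourier transforms, Radon transforms and characteristic varieties in \cite{Br}.

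\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\subsection{Proof of Theorem \ref{thm3}}
Let $\theta=\frac1p-\frac12=\frac{\beta}{1+2\beta}$. Convolution with $\check w$ has norm $\|w\|_\infty$ on $\ell^2$ and norm $\|\check w\|_\infty$ from $\ell^1$ to $\ell^\infty$. By the Riesz--Thorin theorem,
\begin{equation}\label{RT}
\|f*\check w\|_{p'}\leq\|w\|_\infty^{1-2\theta}\|\check w\|_\infty^{2\theta}\|f\|_p.
\end{equation}
We put $u_c=\sigma$, $v_c=0$, $w_0=u_0$ and, for $1\leq i\leq c$,
$$w_i=u_i-u_{i-1}=v_{i-1}-v_i.$$
Then $\sigma=\sum_{i=0}^cw_i$. For $i\geq1$, Proposition \ref{prop} gives $\|w_i\|_\infty\leq Cq^i$ and $\|\check w_i\|_\infty\leq Cq^{\kappa/2-i/(2\beta)}$. Since $1-2\theta=\theta/\beta$, \eqref{RT} yields $\|f*\check w_i\|_{p'}\leq Cq^{\kappa\theta}\|f\|_p$. Also
$$\|f*\check w_0\|_{p'}\leq\|f*\check w_0\|_2\leq C\|f\|_2\leq C\|f\|_p.$$
The theorem follows, because $q^{-m}\sum_{V(\F)}|\hat f|^2=\langle f*\check\sigma,f\rangle$.\qed

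\subsection{Proof of Theorem \ref{thm1}}
a) Let $S=\{P=0,\ \nabla P\neq0\}$, so that $N_\xi$ is the line spanned by $\nabla P(\xi)$. A vector $\eta$ tangent to $C_\nu$ satisfies $\nabla P\cdot\eta=0$, and $(\Hess P)\eta$ is a multiple of $\nabla P$. Such vectors form a space isomorphic to the kernel of the matrix in the theorem, so $\dim C_\nu\leq n-1-r$. Hence \eqref{hyp} holds with $\beta=1/r$ and $\kappa=0$.

b) We take $S=V$. It suffices to show that every $C_\nu$ is finite, since \eqref{hyp} then holds with $\beta=c/m$ and $\kappa=0$. The argument is standard; compare \cite{FL}.

The set $C_\nu$ is cut out by equations of bounded degree. If it is infinite, then by B\'ezout's theorem it contains an irreducible curve $\gamma$ of degree at most some $D_0(n,d)$. The function $\nu\cdot\xi$ has zero differential on $\gamma$. If it were not constant it would be inseparable, and its degree, which is at most $D_0$, would be at least the characteristic. So in large characteristic $\nu\cdot\xi$ is equal to a constant $a$ on $\gamma$.

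Let $P_1,\dots,P_c$ be the defining forms, of degrees $d_1,\dots,d_c$. By Euler's relation, the gradient of the linear form $\nu\cdot\xi-a\xi_0$ lies in the span of the $\nabla P_j$ along $\gamma$, and hence along its projective closure $\overline\gamma$. The $\nabla P_j$ are independent there, so the coefficients give a non-zero section of $\bigoplus_j\O_{\overline\gamma}(1-d_j)$. This is impossible, since each $d_j\geq2$.\qed

\subsection{Proof of Theorem \ref{thm2}}
Here $p=\frac{2n+2}{n+3}$ and $\theta=\frac1{n+1}$. Averaging $f$ over cosets of $\O^n$ leaves $\hat f$ unchanged on $\O^n$ and does not increase $\|f\|_p$, so we may assume that $f$ is constant on these cosets. For any $l\geq k$, $f$ is then a function on $(t^{-l}\O/\O)^n$ and $\hat f$ is a function on $(\O/t^l)^n$. Taking coefficients identifies both groups with $\F^{nl}$, compatibly with the Fourier transform.

The graph of $\phi$ modulo $t^l$ is the set of rational points of a smooth variety $S_l\subset\A^{nl}$, namely the graph of a polynomial map $\A^m\to\A^l$ with $m=(n-1)l$. The integral of $|\hat f(\xi,\phi(\xi))|^2$ over a union of residue classes modulo $t^l$ is $q^{-m}$ times the corresponding sum over $S_l(\F)$.

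We first take $l=k$ and apply \eqref{RT} to $w=q^k\chi_{S_k}$, for which $\|\check w\|_\infty\leq1$. This gives
$$\int_{\O^{n-1}}|\hat f(\xi,\phi(\xi))|^2d\xi\leq q^{\frac{(n-1)k}{n+1}}\|f\|_p^2,$$
which disposes of the region where $|K_\phi|\leq q^{-(n-1)k}$.

Now let $l=(n-1)k$. For an integer $0\leq\kappa<l$, let $V\subset S_l$ be the subvariety on which $K_\phi$ vanishes to order exactly $\kappa$ in $t$. For this $V$, the number $D$ is bounded in terms of $n$, $d$ and $k$. We claim that \eqref{hyp} holds with this $\kappa$ and $\beta=\frac1{n-1}$. Given the claim, Theorem \ref{thm3} shows that
$$\int_{|K_\phi|=q^{-\kappa}}|\hat f(\xi,\phi(\xi))|^2d\xi\leq Cq^{\frac\kappa{n+1}}\|f\|_p^2,$$
and summing over the $l$ values of $\kappa$ completes the proof.

The tangent space to $S_l$ above $\xi$ consists of the vectors $(\eta,\nabla\phi(\xi)\cdot\eta)$ modulo $t^l$. So the conormal vectors are
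$$\nu=s\,(-\nabla\phi(\xi),1),\qquad s\in t^{-l}\overline\F[[t]]\big/\overline\F[[t]].$$
If $s$ has a pole of order exactly $b\geq1$, then $C_\nu$ is the set of points of $V$ above those $\xi'$ with $\nabla\phi(\xi')\equiv\nabla\phi(\xi)$ modulo $t^b$.

Let $\F'$ be any finite field over which $\xi$ and $s$ are defined, with $Q$ elements. Let $\Omega\subset\F'[[t]]^{n-1}$ be the union of the residue classes in $C_\nu(\F')$. On $\Omega$ the Jacobian of $\nabla\phi$ has absolute value $Q^{-\kappa}$, and by B\'ezout's theorem $\nabla\phi$ is at most $d^{n-1}$-to-one there. Its image lies in one class modulo $t^b$. Changing variables, we obtain
$$Q^{-\kappa}Q^{-m}\,\#C_\nu(\F')=Q^{-\kappa}|\Omega|\leq d^{n-1}Q^{-(n-1)b}.$$
Since this holds for all such $\F'$, the Lang--Weil estimate gives $\dim C_\nu\leq m+\kappa-(n-1)b$. Thus $\nu\in N_\xi(e)$ implies $b\leq\frac{m-e+\kappa}{n-1}$. The elements $s$ with a pole of order at most $b$ form a space of dimension $b$, and the claim follows.\qed

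\section{Proof of Proposition \ref{prop}}\label{sec3}

We use the unitary transform $\FT g=q^{n/2}\check g$. We fix $i$ and put
$$\mu=q^i,\qquad\lambda=q^{\frac{n+\kappa}2-\frac{i+1}{2\beta}}.$$
Our task is to write $\sigma=u+v$ with $\|u\|_\infty\leq C\mu$ and $\|\FT v\|_\infty\leq C\lambda$.

\subsection{Trace functions}
Fix a prime $\ell$ different from the characteristic and identify $\Ql$ with $\mathbb C$. In this subsection sheaves and complexes are mixed $\Ql$-sheaves and complexes on $\A^n$ over $\F$. We write $t_A$ for the trace function of $A$ on $\F^n$, $\H^j(A)$ for its cohomology sheaves, and $\mathbf 1_V$ for the constant sheaf on $V$ extended by zero. We also write $\FT A$ for the Fourier--Deligne transform, twisted so that $t_{\FT A}=(-1)^n\FT t_A$.

The \emph{complexity} of $A$ is the largest total Betti number of the restriction of $A$, extended by zero to $\P^n$, to a generic linear subspace of any dimension \cite{SFFK}. When complexities are assumed to be at most $B$, the constant $C$ may depend on $n$, $D$ and $B$, but on nothing else. We use the following known facts.\medskip

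\noindent(F1) (\cite[\S\S6, 7]{SFFK}) The sheaf $\mathbf 1_V$ has complexity at most $C$. If $A$ has complexity at most $B$, then each stalk of $A$ has total dimension at most $C$, and $\FT^{\pm1}A$, $\H^j(A)$ and $A\otimes\mathbf 1_V$ have complexity at most $C$. The perverse cohomology sheaves of $A$ have at most $C$ geometrically simple constituents in all, each of complexity at most $C$.\smallskip

\noindent(F2) (\cite[\S\S4, 5]{BBD}) A simple perverse sheaf is pure, and its trace function vanishes unless it is geometrically simple. If $A$ has weights at most $w$, then the constituents of ${}^pH^j(A)$ have weights at most $w+j$. If $M$ is a geometrically simple perverse sheaf whose support has dimension $\delta$, then $\H^{-j}(M)=0$ unless $0\leq j\leq\delta$, and for $j<\delta$ the support of $\H^{-j}(M)$ has dimension at most $j-1$.\smallskip

\noindent(F3) (\cite{KL}, \cite{La}) The transform $\FT$ is invertible. It preserves perversity, geometric simplicity, and purity of a given weight.\smallskip

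\noindent(F4) (\cite[\S7]{SFFK}, from \cite{De}) Let $M$ and $M'$ be geometrically simple perverse sheaves, pure of weight zero and of complexity at most $B$. Then $\big|\|t_M\|_2^2-1\big|\leq Cq^{-1/2}$. If $M$ and $M'$ are not geometrically isomorphic, then $|\langle t_M,t_{M'}\rangle|\leq Cq^{-1/2}$.\medskip

By an \emph{atom} we mean the trace function $h=t_M$ of a geometrically simple perverse sheaf $M$ that is pure of weight zero. We write $\delta$ and $\hat\delta$ for the dimensions of the supports of $M$ and $\FT M$. By (F3), $\pm\FT h$ and $\pm\FT^{-1}h$ are atoms. Geometrically isomorphic sheaves give atoms that differ by a factor of modulus one. A \emph{$(B,T)$-sum} is a linear combination of at most $B$ atoms of complexity at most $B$, with coefficients of modulus at most $T$.

\begin{lemma}\label{sheaf}
Let $\mathcal G$ be a sheaf of complexity at most $B$ and weights at most $w$, whose support has dimension at most $y$. Then $|t_{\mathcal G}|\leq Cq^{w/2}$, $t_{\mathcal G}$ vanishes outside a set of at most $Cq^y$ points, and $t_{\mathcal G}$ is a $(C,q^{(w+y)/2})$-sum.
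\end{lemma}

\begin{proof}
The first assertion follows from the bound on stalks in (F1). We have ${}^pH^j(\mathcal G)=0$ for $j>y$, so by (F2) the constituents of the perverse cohomology sheaves have weights at most $w+y$. Since $t_{\mathcal G}$ is the signed sum of their trace functions, (F1) and (F2) give the third assertion.

The support of $\mathcal G$ lies in the union of the supports of the geometric constituents, and each of these has dimension at most $y$. The degree of such a support is at most the complexity of the constituent, as one sees by restricting to a generic linear subspace of complementary dimension. It therefore contains at most $Cq^y$ rational points.
\end{proof}

\begin{lemma}\label{atom}
Let $h=t_M$ be an atom of complexity at most $B$. Then $\|h\|_\infty\leq C$ and $\|h\|_1\leq Cq^{\delta/2}$. Moreover $h=h'+h''$, where $\|h'\|_\infty\leq Cq^{-\delta/2}$ and $h''$ is a $(C,q^{-1/2})$-sum.
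\end{lemma}

\begin{proof}
We have $h=\sum_{j=0}^\delta(-1)^jt_{\H^{-j}(M)}$, and $\H^{-j}(M)$ has weights at most $-j$. Let $h'$ be the term with $j=\delta$ and let $h''$ be the sum of the others. Now apply Lemma \ref{sheaf} with $w=-j$, taking $y=\delta$ when $j=\delta$ and $y=j-1$ when $j<\delta$.
\end{proof}

\subsection{Testing $\sigma$ against an atom}
We now work over $\overline\F$. Let $\Lambda$ be a finite field of characteristic $\ell$ in which $\psi$ takes its values after reduction. A constructible complex $A$ of $\Lambda$-modules on a smooth variety has a singular support $\SS(A)$, which is a closed conic subset of the cotangent bundle \cite{Be}. We need four of its properties.\medskip

\noindent(S1) (\cite[\S2]{Be}) Singular support is local for the \'etale topology. If $\pi$ is smooth, every covector in $\SS(\pi^*A)$ is the pullback of a covector in $\SS(A)$.\smallskip

\noindent(S2) (\cite[\S2]{Be}) If $\pi$ is proper, every covector in $\SS(\pi_*A)$ pulls back, at some point of the fibre, to a covector in $\SS(A)$.\smallskip

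\noindent(S3) (\cite[\S3]{Be}) Let $R$ be the Radon transform of a complex $A$ on $\P^n$, and let $\xi$ be a point of a hyperplane $H$. The conormal line of $H$ at $\xi$ lies in $\SS(A)$ if and only if the conormal line at $H$ of the hyperplane dual to $\xi$ lies in $\SS(R)$.\smallskip

\noindent(S4) (\cite[\S8]{Sa}) Let $A$ be perverse and let $W$ be a smooth subvariety of codimension $s$ whose conormal bundle meets $\SS(A)$ only in the zero section. Then $A|_W[-s]$ is perverse.\medskip

For a non-empty closed set $X\subset\A^n$, let $X_0$ be the cone, including the origin, over the set of points at infinity of $X$. Then $\dim X_0=\dim X$.

\begin{lemma}\label{uncert}
Let $A$ be a constructible complex of $\Lambda$-modules on $\A^n$ whose Fourier transform is supported in $X$. Then $\SS(A)\subset\A^n\times X_0$.
\end{lemma}

\begin{proof}
Let $\nu\notin X_0$. After a linear change of coordinates we may assume that $\nu=(1,0,\dots,0)$. We write $\xi=(\xi_1,\xi')$ and use $(a,z)\in\A^{n-1}\times\A^1$ as coordinates for the hyperplanes $\{\xi_1+a\cdot\xi'=z\}$. The set $U=\{a\mid(1,a)\notin X_0\}$ is an open neighbourhood of $0$. Let $R$ be the restriction to $U\times\A^1$ of the Radon transform of $A$, where $A$ is extended by zero to $\P^n$. Shifts and Tate twists play no role and will be ignored.

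By base change and the projection formula, the Fourier transform of $R$ in the variable $z$ is the pullback $E$ of $\FT A$ under the map $(a,\rho)\mapsto(\rho,\rho a)$. Fourier inversion in $z$ therefore gives
$$R\cong\pi_{1!}G,\qquad G=\pi_2^*E\otimes\mathcal L_\psi(-\rho z).$$
Here $G$ is a complex on $\{(a,\rho,z)\mid a\in U\}$, $\mathcal L_\psi$ is the Artin--Schreier sheaf, $\pi_1$ forgets $\rho$ and $\pi_2$ forgets $z$. Since $\mathcal L_\psi(-\rho z)$ is \'etale locally constant, (S1) shows that no covector in $\SS(G)$ has a $dz$ component.

The map $(a,\rho)\mapsto(\rho,\rho a)$ extends to a map $U\times\P^1\to\P^n$. It sends $(a,\infty)$ to the point at infinity in the direction $(1,a)$, which is not in the closure of $X$. So the extension of $G$ by zero to $\rho\in\P^1$ vanishes near $\rho=\infty$. We may thus apply (S2), and we find that no covector in $\SS(R)$ has a $dz$ component.

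If $(\xi,\nu)$ were in $\SS(A)$, then by (S3) the covector $dz-\xi'\cdot da$ at the point $(0,\xi_1)$ would be in $\SS(R)$. This is a contradiction.
\end{proof}

The next lemma is the only place where \eqref{hyp} is used. It says that an atom can be large on $V$ only if its Fourier transform is spread out.

\begin{lemma}\label{dim}
Let $t_M$ be an atom. Suppose that the set of points of $V$ at which $\H^{-j}(M)$ has a non-zero stalk has dimension $y\geq0$, and that $b_0=c+y-j\geq1$. Then
$$\hat\delta+n+\kappa\geq j+2b_0+\frac{b_0}{\beta}.$$
\end{lemma}

\begin{proof}
Let $X$ be the support of $\FT M$. We first pass to finite coefficients. Choose a torsion-free perverse lattice for $\FT M$ on $X$, over the integers of a finite extension of $\mathbb Q_\ell$, and let $\Lambda$ be the residue field. The reduction of this lattice is a perverse sheaf of $\Lambda$-modules supported in $X$. The inverse Fourier transform of the lattice is an integral model of $M$, and we let $A$ be its reduction. The Fourier transform commutes with reduction and preserves perversity with coefficients in $\Lambda$ \cite{KL}. So $A$ is perverse and $\FT A$ is supported in $X$. By universal coefficients, $\H^{-j}(A)$ has a non-zero stalk wherever $\H^{-j}(M)$ does.

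Choose an irreducible locally closed set $Y\subset V$ of dimension $y$ on which the stalks of $\H^{-j}(A)$ are non-zero and $b=\dim(N_\xi\cap X_0)$ is constant. We will show that
\begin{equation}\label{two}
b\geq b_0\qquad\text{and}\qquad\hat\delta\geq y+b+\frac b\beta-m-\kappa.
\end{equation}
The lemma then follows on replacing $b$ by $b_0$ and substituting $y=b_0+j-c$.

Fix $\xi\in Y$. Since $N_\xi\cap X_0$ is a closed cone of dimension $b$, there is a subspace $L\subset N_\xi$ of dimension $c-b$ with $L\cap X_0=\{0\}$. Near $\xi$, choose $c-b$ functions that vanish on $S$ and whose differentials at $\xi$ span $L$, and let $W$ be their zero set. After shrinking $W$ about $\xi$, it is smooth and each of its conormal spaces meets $X_0$ only at $0$. By Lemma \ref{uncert} and (S4), $A|_W[b-c]$ is perverse. Hence the support of $\H^{-j}(A|_W)$ has dimension at most $j-c+b$. This support contains a neighbourhood of $\xi$ in $Y$, so $y\leq j-c+b$. This is the first inequality in \eqref{two}. In particular $b\geq1$.

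The set $\{(\xi,\nu)\mid\xi\in Y,\ \nu\in N_\xi\cap X_0,\ \nu\neq0\}$ has dimension $y+b$. Let $\Sigma$ be an irreducible component of that dimension. Some fibre of $\Sigma\to Y$, say the one over $\xi$, has dimension $b$. Let $e$ be the dimension of the generic fibre of the projection of $\Sigma$ onto its image in $X_0$. Then
$$e\geq y+b-\hat\delta.$$
Every fibre of this projection has local dimension at least $e$ at each of its points, and the fibre over $\nu$ is a subset of $C_\nu$. Therefore $\nu\in N_\xi(e)$ whenever $(\xi,\nu)\in\Sigma$. By \eqref{hyp},
$$b\leq\beta(m-e+\kappa)\leq\beta(m-y-b+\hat\delta+\kappa),$$
which is the second inequality in \eqref{two}.
\end{proof}

\begin{corollary}\label{test}
If $h=t_M$ is an atom of complexity at most $B$, then
$$|\langle\sigma,h\rangle|\leq C\big(\mu q^{\delta/2}+\lambda q^{\hat\delta/2}\big).$$
\end{corollary}

\begin{proof}
Let $0\leq j\leq\delta$ be such that $\H^{-j}(M)\otimes\mathbf 1_V$ is non-zero, and define $y$ and $b_0$ as in Lemma \ref{dim}. By Lemma \ref{sheaf}, the contribution of $\H^{-j}(M)$ to $\langle\sigma,h\rangle$ is at most
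$$Cq^{c+y-j/2}=Cq^{b_0+j/2}.$$
If $b_0\leq i$ this is at most $C\mu q^{\delta/2}$. Otherwise $b_0\geq i+1$, and Lemma \ref{dim} gives
$$b_0+\frac j2\leq\frac{\hat\delta+n+\kappa}2-\frac{i+1}{2\beta},$$
so that the contribution is at most $C\lambda q^{\hat\delta/2}$.
\end{proof}

\subsection{The iteration}

\begin{lemma}\label{step}
Suppose that $\sigma=u+v+g$, where $\|u\|_\infty\leq B\mu$, $\|\FT v\|_\infty\leq B\lambda$ and $g$ is a $(B,BT)$-sum. Then there is another such decomposition, with $T$ replaced by $q^{-1/2}T$ and with $B$ replaced by a constant depending only on $n$, $D$ and $B$.
\end{lemma}

\begin{proof}
We combine the atoms in $g$ that come from geometrically isomorphic sheaves. Let $ah$ be one of the resulting terms, so that $|a|\leq CT$. By (F4),
$$|a|\leq|\langle g,h\rangle|+Cq^{-1/2}T.$$
On the other hand, Plancherel's theorem gives
$$\langle g,h\rangle=\langle\sigma,h\rangle-\langle u,h\rangle-\langle\FT v,\FT h\rangle.$$
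We estimate the first term by Corollary \ref{test}. For the other two we use the bounds $\|h\|_1\leq Cq^{\delta/2}$ and $\|\FT h\|_1\leq Cq^{\hat\delta/2}$ of Lemma \ref{atom}. It follows that
$$|a|\leq C\max\big\{\mu q^{\delta/2},\ \lambda q^{\hat\delta/2},\ q^{-1/2}T\big\}.$$

If the maximum is the first quantity, we split $h=h'+h''$ by Lemma \ref{atom} and add $ah'$ to $u$. We have $\|ah'\|_\infty\leq C\mu$, and what is left, $ah''$, is a $(C,Cq^{-1/2}T)$-sum.

If the maximum is the second quantity, we apply Lemma \ref{atom} on the Fourier side to write $\FT h=h_1'+h_1''$, and we add $a\FT^{-1}h_1'$ to $v$. We have $\|ah_1'\|_\infty\leq C\lambda$. What is left, $a\FT^{-1}h_1''$, is a $(C,Cq^{-1/2}T)$-sum by (F1) and (F3).

In the remaining case $ah$ is already such a sum, and we leave it in $g$. There are at most $B$ terms to treat, so the lemma follows.
\end{proof}

We can now finish the proof of Proposition \ref{prop}. By Lemma \ref{sheaf} applied to $\mathbf 1_V$, $\sigma$ is a $(C,q^{3n/2})$-sum. We start from $u=v=0$, $g=\sigma$ and $T=q^{3n/2}$, and apply Lemma \ref{step} $3n$ times. This gives $\sigma=u+v+g$, where $\|u\|_\infty\leq C\mu$, $\|\FT v\|_\infty\leq C\lambda$ and $g$ is a $(C,C)$-sum. The constant depends only on $n$ and $D$. By Lemma \ref{atom}, $\|g\|_\infty\leq C\leq C\mu$, so we may take $u_i=u+g$ and $v_i=v$.\qed

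\end{document}
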